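\documentclass{amsart}
\usepackage{amssymb,mathrsfs,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\S}{\mathcal{S}}
\newcommand{\QQ}{\mathscr{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fz}{\mathfrak{z}}

\begin{document}

\title[Asymptotics for restricted multiplication tables]{Asymptotic formulas for multiplication tables with restricted prime factors}
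\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H_Q(x,y,z)$ count the integers up to $x$ that are composed of primes from a set $Q$ and have a divisor in $(y,z]$. For $Q$ of relative density $\delta$, Schlitt found the order of magnitude of $H_Q(x,y,2y)$. Under a weaker hypothesis we prove an asymptotic formula, valid for all $y\le\sqrt x$ and all $\delta\in(0,1]$, and uniform across the phase transition at $\delta=1/\log4$. Above the transition it contains a periodic factor, which we show to be non-constant outside a countable set of densities. We also obtain the asymptotic size of the restricted multiplication table, and the order of magnitude of $H_Q(x,y,z)$ for $2y\le z\le y^2$ without assuming that $Q$ has a density.
\end{abstract}
\maketitle

\section{Introduction}

For a set $Q$ of primes, let $\S_Q$ be the set of positive integers whose prime factors all lie in $Q$. Put $S_Q(x)=\#(\S_Q\cap[1,x])$, $\pi_Q(x)=\#(Q\cap[1,x])$ and
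\begin{align*}
H_Q(x,y,z)&=\#\{n\in\S_Q\cap[1,x]: n\text{ has a divisor in }(y,z]\},\\
A_Q(N)&=\#\{ab: a,b\in\S_Q\cap[1,N]\}.
\end{align*}
When $Q$ consists of all primes, estimating $A_Q(N)$ is the multiplication table problem of Erd\H os, and Ford \cite{Ford} determined the order of magnitude of both quantities. Schlitt extended the case $z=2y$ as follows.

\begin{theorem}[Schlitt \cite{Schlitt}, 2026]\label{thm:old}
Suppose that $\delta\ge c>0$ and
\begin{equation}\label{eq:old}
|\pi_Q(t)-\delta t/\log t|\le\kappa t/(\log t)^2\qquad(t\ge2).
\end{equation}
Then, for $y_0(c,\kappa)\le y\le\sqrt x$,
$$H_Q(x,y,2y)\asymp_{c,\kappa}\frac{x\,E(y;\delta)}{(\log x)^{1-\delta}(\log y)^{G(\delta)}},\qquad
G(\delta)=\begin{cases}1-\delta,&\delta\le\frac1{\log4},\\ \delta-\frac{1+\log(\delta\log2)}{\log2},&\delta\ge\frac1{\log4}.\end{cases}$$
Here $E(y;\delta)$ is an explicit factor. For fixed $\delta$ below, at, or above $1/\log4$, it has order $1$, $(\log\log y)^{-1/2}$, or $(\log\log y)^{-3/2}$, respectively.
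\end{theorem}

We replace $\asymp$ by $\sim$ throughout the range of this theorem, and we weaken \eqref{eq:old}. Fix $c,\kappa>0$ and a function $\varepsilon(t)$ tending to $0$. Let $\QQ$ be the family of all $Q$ such that, for some $\delta\in[c,1]$ and all $t\ge2$,
\begin{equation}\label{eq:hyp}
\Big|\pi_Q(t)-\frac{\delta t}{\log t}\Big|\le\frac{\varepsilon(t)t}{\log t},\qquad
\bigg|\sum_{p\le t,\ p\in Q}\frac1p-\delta\log\log t\bigg|\le\kappa.
\end{equation}
This family is compact for pointwise convergence of indicator functions, and $\delta$ is a continuous function on it. Define
$$\Pi(y)=\prod_{p\le y,\ p\in Q}\Big(1-\frac1p\Big)^{-1},\qquad \lambda=\lambda(y)=\sum_{p\le y,\ p\in Q}\frac2p,\qquad v=v(y)=\frac{\log\log y}{\log2},$$
\begin{equation}\label{eq:M}
\cM(y)=\frac{e^{-\lambda/2}}{\log y}\sum_{0\le k\le v}\frac{\lambda^k}{k!}\cdot\frac{v-k}{v}.
\end{equation}

\begin{theorem}\label{thm:main}
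There is a continuous function $\cC:\QQ\times[0,\frac32]\times\R/\Z\to(0,\infty)$ such that, as $y\to\infty$,
$$H_Q(x,y,2y)\sim\cC\Big(Q,\ \frac{\log y}{\log x}+\frac{y^2}x,\ v(y)\Big)\,S_Q(x)\,\cM(y),$$
uniformly for $Q\in\QQ$ and $x\ge y^2$. It is given by \eqref{eq:Csub} and \eqref{eq:Csuper}. If $\delta\le1/\log4$, it does not depend on its third argument.
\end{theorem}

The term $y^2/x$ matters only when $y\asymp\sqrt x$, where the symmetry $d\mapsto n/d$ affects the count. The uniformity gives the exact profile of the phase transition: if $(\delta\log4-1)\sqrt v\to t$, then by the central limit theorem
$$\cM(y)\sim\frac{e^{\lambda/2}}{\sqrt{2\pi v}\,\log y}\int_t^\infty(w-t)e^{-w^2/2}\,dw.$$
For a fixed set $Q$ the result takes the following form. Let $L(a)$ be the measure of $\bigcup_{d\mid a}[\log d,\log 2d]$.

\begin{theorem}\label{thm:fixed}
Fix $Q$ satisfying \eqref{eq:old} with $\delta>0$. Let $y\to\infty$, $x/y^2\to\infty$ and $\log y/\log x\to\alpha\in[0,\frac12]$. Then
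$$H_Q(x,y,2y)\sim\frac{x}{(\log x)^{1-\delta}(\log y)^{G(\delta)}}\cdot
\begin{cases}
C_Q(1-\alpha)^{\delta-1},&\delta<1/\log4,\\
C_Q(1-\alpha)^{\delta-1}(\log\log y)^{-1/2},&\delta=1/\log4,\\
f_{Q,\alpha}(v(y))(\log\log y)^{-3/2},&\delta>1/\log4,
\end{cases}$$
where $C_Q>0$, and $f_{Q,\alpha}$ is positive, real analytic and $1$-periodic. In the first case
\begin{equation}\label{eq:subconst}
\frac{H_Q(x,y,2y)}{S_Q(y)S_Q(x/y)}\longrightarrow\lim_{t\to\infty}\frac1{\Pi(t)^2}\sum_{a\in\S_Q,\ P^+(a)\le t}\frac{L(a)}a.
\end{equation}
For each $\alpha$ there is a countable set such that, whenever $\delta>1/\log4$ lies outside it, $f_{Q,\alpha}$ is non-constant for every such $Q$ of density $\delta$.
\end{theorem}

An asymptotic formula for the multiplication table does not follow formally from one for $H_Q(x,y,2y)$, but it comes out of the same proof.

\begin{theorem}\label{thm:table}
There is a continuous function $\cC':\QQ\times\R/\Z\to(0,\infty)$, independent of its second argument when $\delta\le1/\log4$, such that uniformly for $Q\in\QQ$,
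$$A_Q(N)\sim\cC'(Q,v(N))\,S_Q(N^2)\,\cM(N).$$
If $Q$ is fixed and $\delta<1/\log4$, then, with $d_1<\dots<d_{\tau(a)}$ the divisors of $a$,
\begin{equation}\label{eq:tableconst}
\frac{A_Q(N)}{S_Q(N)^2}\longrightarrow\lim_{t\to\infty}\frac1{2\Pi(t)^2}\sum_{a\in\S_Q,\ P^+(a)\le t}\frac1a\bigg(\tau(a)-\sum_{i<\tau(a)}\frac{d_i}{d_{i+1}}\bigg).
\end{equation}
\end{theorem}

For the order of magnitude, no density is needed, and longer intervals can be treated.

\begin{theorem}\label{thm:general}
Let $c>0$, $2^{10}\le y\le\sqrt x$ and $2y\le z\le y^2$. Let $Q$ be any set of primes with $\#(Q\cap(t,2t])\ge ct/\log t$ for $y^{1/3}\le t\le x$. Then
$$H_Q(x,y,z)\asymp_c\frac{x\,\Pi(x)}{\log x}\cdot\frac{\Pi(z/y)\log(z/y)}{\Pi(y)\log y}\sum_{k\ge0}\ \sum_{\substack{p_1<\dots<p_k\le y\\ p_i\in Q,\ p_i>(z/y)^{2^i}}}\frac{2^k}{p_1\cdots p_k}.$$
The upper bound holds for every set of primes, with an absolute constant.
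\end{theorem}

The closest earlier asymptotic results concern permutations. Green and Sawhney \cite{GS} found an asymptotic formula, with a periodic factor, for the limiting probability that a random permutation fixes a set of size $k$. This is the analogue of our case $\delta=1$, $\alpha=0$. They also announced an asymptotic formula for the unrestricted multiplication table, and we claim no priority when $Q$ is the set of all primes. The shape of our answer for $\delta>1/\log4$ is modelled on theirs. The statistics $\ell$ and $\varrho$ below, the Poisson law that combines them, and the expansion in values of $\Gamma$ all have their origin in \cite{GS}, although we use no result from that paper. Green and Sawhney conjecture that their periodic factor is non-constant. The exceptional set in Theorem \ref{thm:fixed} is not explicit, so we do not settle this question at any prescribed density, including $\delta=1$.

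Burnette \cite{Burnette} studied the same problem for Ewens permutations, whose parameter plays the role of $\delta$. For a fixed parameter below $1/\log4$ he obtained an asymptotic formula with a power saving, including the effect of complementation. At and above $1/\log4$ he obtained the order of magnitude. Finally, Theorem \ref{thm:general} should be compared with the work of Ford \cite{FordRough}, which treats $z=2y$ when $Q$ consists of all primes above a given bound.

\begin{remark}
Given the first condition in \eqref{eq:hyp}, the second is necessary for the estimate of Theorem \ref{thm:old}. Indeed, if $y$ is fixed and $p\in Q\cap(y,2y]$, then $S_Q(x/p)\le H_Q(x,y,2y)\le S_Q(x)$. Wirsing's theorem \cite{Wirsing} gives $S_Q(x)\asymp x\Pi(x)/\log x$, so that estimate forces $\Pi(x)\asymp(\log x)^\delta$.
\end{remark}

\subsection*{Outline of the proof of Theorem \ref{thm:main}}
We first solve the problem for a random integer with independent prime factors, and then transfer the answer. Let $\bn_Y$ take each value $n\in\S_Q$ with $P^+(n)\le Y$ with probability $1/(n\Pi(Y))$. Put $K=\log Y$ and fix $b\in(0,\infty]$. Let $I_1,I_2\subset[0,K]$ be intervals of length $\eta$ whose left endpoints are at distance $s$. Consider the event
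\begin{equation}\label{eq:H}
\cH=\{\log\bn_Y\le bK,\text{ and }\log d\in I_1\cup I_2\text{ for some }d\mid\bn_Y\}.
\end{equation}
We call a sequence of such data \emph{convergent} if $Y\to\infty$, $Q$ converges in $\QQ$, $v(Y)\to\xi$ in $\R/\Z$, $\eta$ converges in $(0,\infty)$, $s$ converges in $[0,\infty]$, and $I_l/K$ shrinks to a point $\alpha_l\in(0,1]$ for $l=1,2$. We use the same letter for a parameter and its limit.

\begin{proposition}\label{prop:model}
Along any convergent sequence,
$$\P(\cH)/\cM(Y)\longrightarrow\Psi_b(Q,\xi;\eta,s;\alpha_1,\alpha_2)<\infty,$$
where $\Psi_b$ is given by \eqref{eq:Psisub} and \eqref{eq:Psisuper}. The limit is continuous in $b\in(0,\infty]$.
\end{proposition}

\begin{proposition}\label{prop:transfer}
Let $Q$ converge in $\QQ$, and put $c_\delta=e^{\gamma\delta}\Gamma(1+\delta)$. Suppose that $y\to\infty$, $x\ge y^2$, $\log y/\log x\to\alpha$ and $y^2/x\to\beta$.
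\begin{enumerate}[label=(\roman*)]
\item If $\alpha=0$ and $v(2y)\to\xi$ in $\R/\Z$, then
$$\frac{H_Q(x,y,2y)}{S_Q(x)\cM(2y)}\to\Psi_\infty(Q,\xi;\log2,0;1,1).$$
\item If $\alpha>0$ and $v(x)\to\xi$ in $\R/\Z$, then, with $\log0=-\infty$,
$$\frac{H_Q(x,y,2y)}{S_Q(x)\cM(x)}\to c_\delta\int_0^\infty e^{-w}\,\Psi_1\big(Q,\xi;\log2,|w+\log(2\beta)|;\alpha,1-\alpha\big)\,dw.$$
\item If $N\to\infty$ and $v(N^2)\to\xi$ in $\R/\Z$, then
$$\frac{A_Q(N)}{S_Q(N^2)\cM(N^2)}\to c_\delta\int_0^\infty e^{-w}\,\Psi_1(Q,\xi;w,0;\tfrac12,\tfrac12)\,dw.$$
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:table}]
Take a sequence with $y\to\infty$ along which the three arguments of $\cC$ converge, the second to $\varpi$. Since $\beta>0$ forces $\alpha=\frac12$, we have $\alpha=\min(\varpi,\frac12)$ and $\beta=(\varpi-\frac12)^+$. By Proposition \ref{prop:transfer} and Lemma \ref{lem:M} below, $H_Q(x,y,2y)/(S_Q(x)\cM(y))$ tends to a finite limit $\cC$ that depends only on the limits of the three arguments. It is positive by \eqref{eq:positive}.

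Every point of $\QQ\times[0,\frac32]\times\R/\Z$ is the limit of such a sequence. A diagonal argument therefore shows that $\cC$ is continuous, and compactness then gives uniformity. The same reasoning applies to $A_Q(N)$, with positivity following from $A_Q(N)\ge H_Q(N^2/4,N/4,N/2)$. The limits are evaluated in Section \ref{sec:constant}, where the remaining assertions and Theorem \ref{thm:fixed} are proved.
\end{proof}

This argument gives no rate of convergence.

\subsection*{Outline of the proof of Proposition \ref{prop:model}}
As in \cite{Ford}, only those integers matter whose $i$-th prime factor satisfies $\log p_i\gg2^i$. This is a barrier condition on a random walk. We condition on all but a bounded number of the largest prime factors. The event $\cH$ then asks a subset sum of their logarithms to fall in a given set. Lemma \ref{lem:poisson} shows that this probability depends asymptotically only on the measure and location of the set, and not on its additive structure. The barrier in turn allows us to compute the measure from the smallest prime factors and the number of the others. What remains is the joint law of the two ends of the walk, which we get from an exact formula for Smirnov statistics.

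\subsection*{Notation}
The letter $p$ denotes a prime and $q$ a prime power. We write $P^+(n)$ for the largest prime factor of $n$, with $P^+(1)=1$, and $\tau$, $\Lambda$, $\gamma$ for the divisor function, the von Mangoldt function and Euler's constant. Also $t^+=\max(t,0)$, $|J|$ is Lebesgue measure, and $\E[X;\cA]=\E[X1_\cA]$. Except in Section \ref{sec:general}, implied constants may depend on the family $\QQ$.

\section{Useful Lemmas}\label{sec:useful}

Fix $\eta_0>0$, and call $J\subset\R$ \emph{thick} if it is a finite union of intervals of length at least $\eta_0$. For thick $J$, Chebyshev's bound and \eqref{eq:hyp} give
\begin{equation}\label{eq:primes}
\sum_{\log q\in J}\frac{\Lambda(q)}q\ll|J|,\qquad\sum_{p\in Q,\ \log p\in J}\frac{\log p}p\sim\delta|J|,
\end{equation}
the latter uniformly for $Q\in\QQ$ as $\inf J\to\infty$.

Since $-\log(1-u)=\sum_l u^l/l$, the integer $\bn_Y$ is the product of the points of a Poisson process with intensity $1/(lp^l)$ at $p^l$, for $p\in Q$, $p\le Y$ and $l\ge1$. Let $\bg$ be the product of the points with $l\ge2$. Then $\E\bg^{1/3}\le\exp(\sum_p\sum_{l\ge2}p^{-2l/3})\ll1$. We often use Mecke's formula \cite[Theorem 4.1]{LP}: a Poisson process $\mathcal X$ of intensity $\mu$ satisfies
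$$\E\sum_{t\in\mathcal X}f(t,\mathcal X\setminus t)=\int\E f(t,\mathcal X)\,d\mu(t)\qquad(f\ge0).$$

Let $F$ be the distribution function of the sum of the points of a Poisson process of intensity $\delta\,dt/t$ on $(0,1]$. It is continuous, and $F(t)=t^\delta/c_\delta$ for $0\le t\le1$; see \cite[Chapter 4]{ABT}. If $Q$ converges in $\QQ$ and $Y\to\infty$, then by \eqref{eq:primes} the points $\log p/\log Y$ exceeding any fixed $\epsilon$ converge in law to those of this process. The other points contribute $O(\epsilon)$ in mean. Hence $\log\bn_Y/\log Y$ has limiting distribution function $F$.

For $\eta>0$ and $s\ge0$ put
\begin{equation}\label{eq:L}
L_{\eta,s}(m)=\frac12\bigg|\bigcup_{d\mid m}\Big(\log d+\big([0,\eta]\cup[s,s+\eta]\big)\Big)\bigg|.
\end{equation}
For large $s$ this equals $L_\eta(m)=L_{\eta,\infty}(m):=|\bigcup_{d\mid m}(\log d+[0,\eta])|$. We have $\frac12L_\eta=L_{\eta,0}\le L_{\eta,s}\le L_\eta$, and for all $m,m'$,
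\begin{equation}\label{eq:Lbounds}
L_\eta(m)\le L_\eta(mm')\le\min\big\{\tau(m'),\,2+\eta^{-1}\log m'\big\}L_\eta(m).
\end{equation}

Let $\eta\ge\eta_0$. A \emph{block system} consists of $V$ independent Poisson processes of primes, called blocks, with the following properties. In block $j$ each prime $p$ has intensity at most $1/p$ and satisfies $\log p\asymp2^j\eta$, and the total intensity is $\theta_j/2$, where $\theta_j\le1.4$. Given the sizes of the blocks, the points are independent, and by \eqref{eq:primes} a point $p$ of block $j$ satisfies
\begin{equation}\label{eq:anti}
\P(\log p\in J)\ll|J|/(\theta_j2^j\eta)\qquad(J\text{ thick}).
\end{equation}
Let $N_j$ be the number and $\mm_j$ the product of the points in the first $j$ blocks. For fixed $g$ and $s$, and integers $R\ge1$, put
$$W_j=N_j-j,\qquad\cE_R=\{W_j<R\text{ for }0\le j\le V\},\qquad\ell_j=2^{-N_j}L_{\eta,s}(g\mm_j).$$
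The sequence $\ell_j$ is non-increasing and at most $\eta\tau(g)$. Let $\P^*$ be the law in which the intensities of all blocks are doubled. Under $\P^*$, block $j$ has mean size $\theta_j$, and
\begin{equation}\label{eq:tilt}
\E X=e^{\lambda/2}\,\E^*[2^{-N_V}X],\qquad\text{where }\lambda=\theta_1+\dots+\theta_V.
\end{equation}
The next lemma is proved in Section \ref{sec:barrier}.

\begin{lemma}\label{lem:harnack}
For all means $\theta_j\in[0,1.4]$ and all integers $R,h\ge1$,
$$\P^*(\cE_R)\ll(3/2)^R\,\P^*(\cE_1),\qquad\sum_{j=0}^V\P^*(\cE_R,\ W_j=R-h)\ll(3/2)^h\,\P^*(\cE_R).$$
\end{lemma}

\begin{lemma}\label{lem:L}
The following hold in any block system.
\begin{enumerate}[label=(\roman*)]
\item Given all block sizes and the points of the first $j-1$ blocks, $\ell_{j-1}-\ell_j$ vanishes if block $j$ is empty, and otherwise has mean $O(\tau(g)^2\eta\,\theta_j^{-1}2^{W_j})$.
\item $\E^*[2^{-N_V}L_\eta(\mm_V);\ \max_jW_j=R]\ll\eta\,(3/4)^R\,\P^*(\cE_1)$ for $R\ge0$.
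\item $\E L_\eta(\mm_V)\asymp\eta\,e^{\lambda/2}\,\P^*(\cE_1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Add the points one at a time. Just before the $i$-th point $p$ is added, the union $J$ in \eqref{eq:L} has measure at most $2^i\eta\tau(g)$. Adding $p$ lowers the normalized measure by $2^{-i-1}|J\cap(J+\log p)|$. By \eqref{eq:anti} this has mean $\ll2^{-i}|J|^2/(\theta_j2^j\eta)\le\tau(g)^2\eta\,\theta_j^{-1}2^{i-j}$. Sum over $i\le N_j$.

(ii) If $W_j=R$, then $2^{-N_V}L_\eta(\mm_V)\le2^{-R-j}(\eta+\log\mm_j)$. Deleting a point preserves $\cE_{R+1}$, so Mecke's formula gives
$$\E^*[\log\mm_j;\ \cE_{R+1},\ W_j=R]\ll2^j\eta\,\P^*(\cE_{R+1},\ W_j=R-1).$$
Sum over $j$ and apply both parts of Lemma \ref{lem:harnack}.

(iii) The upper bound follows from (ii) and \eqref{eq:tilt}. For the lower bound take $g=1$, $s=\infty$, and let $T$ be a large constant. If $V\le T$, use the event that there are no points. Otherwise let $\cA$ be the event that $N_T=0$ and $W_j\le-T$ for all $j\ge T$. Lemma \ref{lem:harnack}, applied to the blocks after the $T$-th, gives $\P^*(\cA)\gg_T\P^*(\cE_1)$. By Mecke's formula, $\E^*[(N_j-N_{j-1})2^{W_j};\cA]\le2\theta_j\E^*[2^{W_j};\cA]$. Hence (i) and Lemma \ref{lem:harnack} give
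$$\E^*[\ell_T-\ell_V;\cA]\ll\eta\sum_{j>T}\E^*[2^{W_j};\cA]\ll\eta\,2^{-T}\P^*(\cA).$$
Since $\ell_T=\eta$ on $\cA$, we get $\E^*\ell_V\ge\frac12\eta\,\P^*(\cA)$ for large $T$.
\end{proof}

\section{The Limit in Proposition \ref{prop:model}}\label{sec:model}

Fix a convergent sequence, and write $v=v(Y)$, $\lambda=\lambda(Y)$, $\cM=\cM(Y)$ and $V=\lfloor v\rfloor$. Our formulas will be periodic in $\xi$, so we may assume that $v-V\to\xi\in[0,1]$. By \eqref{eq:hyp}, $\theta_Y:=\lambda/V=\delta\log4+O(1/V)$. Let $\theta$ be the limit of $\theta_Y$, and put $r=\min(\theta,1)$.

For $0<t\le V$, let $p(t)$ be the least $p\in Q$ with $\lambda(p)\ge\theta_Yt$. Then $\log p(t)\asymp2^t$ by \eqref{eq:hyp}. Moreover $\bn_Y=\bg\prod_ip(t_i)$, where the $t_i$ form a Poisson process of rate $\theta_Y/2$ on $(0,V]$. For large $Y$ the intervals $(j-1,j]$ thus define a block system with every $\theta_j$ equal to $\theta_Y$. For a fixed integer $R\ge1$ put
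$$D=V-N_V,\qquad\cB=\E^*(1-N_V/v)^+,\qquad\nu(\cdot)=\P^*(\cdot\cap\cE_R)/\cB.$$
Note that $\cM=e^{\lambda/2}\cB/K$, and that $\cM\gg K^{-2}$ by \eqref{eq:M}.

We now describe the limits of the two ends of the process. They are measures on configurations of points $t_i\in(0,\infty)$, for which blocks, $N_j$ and $W_j$ are defined in the same way. For integers $u\ge1$ let
$$U_r(u)=\sum_{0\le j<u}\frac{(r(j-u))^j}{j!}e^{r(u-j)},\qquad\text{and for $\theta>1$ let}\quad\fz(\xi)=\sum_{t\in\xi+\Z}t^+\theta^{-t}.$$
The next two lemmas are proved in Section \ref{sec:barrier}, and the third in Section \ref{sec:poisson}.

\begin{lemma}\label{lem:measures}
For integers $R,w\ge1$ there are measures $\fm_R^-$ and $\fm_w^+$, of masses $U_r(R)\ge1$ and $w$, whose restrictions to the configuration in $(0,T]$ have densities
$$U_r(R-W_T)1_{\max_{j\le T}W_j<R}\qquad\text{and}\qquad(w+W_T)1_{\min_{j\le T}W_j>-w}$$
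with respect to the Poisson laws of rates $r$ and $1$, for every integer $T$. They increase with $R$ and $w$ to measures $\fm^-$ and $\fm^+$. If $r<1$, then $(1-r)\fm^-$ is the Poisson law of rate $r$. If $r=1$, then $\sum_j2^{W_j}$ is $\fm_R^-$-integrable. Finally, $\sum_j(2^{-W_j}+2^{-j}N_j)$ is $\fm_w^+$-integrable.
\end{lemma}

We put $\fm_w^+=0$ for $w\le0$.

\begin{lemma}\label{lem:ends}
Fix $R$ and an integer $T\ge1$.
\begin{enumerate}[label=(\roman*)]
\item We have $\P^*(\cE_1)\asymp\cB$ and $\int\sum_{T<j\le V-T}2^{W_j}\,d\nu\ll_RT^{-1/2}$.
\item If $\theta\le1$, then $D\to\infty$ and $N_V/V\to\theta$ in $\nu$-measure. The $\nu$-distribution of the first $T$ block sizes tends in total variation to their $\fm_R^-$-distribution.
\item If $\theta>1$, then $v\cB\sim\theta^\xi\fz(\xi)\P^*(D=0)$. The joint $\nu$-distribution of $D$, the first $T$ block sizes, and the last $T$ block sizes in reverse order converges in total variation. On $D=d$ the limit is that induced by $\fz(\xi)^{-1}\theta^{-d-\xi}\,\fm_R^-\otimes\fm_{R+d}^+$.
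\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:poisson}
Fix block sizes with $\sum_j(2^{-W_j}+2^{-j}N_j)<\infty$. Let the points $t_1,t_2,\dots$, listed block by block, be independent and uniform in their blocks. Put $x_i=2^{-t_i}$ and $\Sigma=\sum_ix_i$. Let $e_1,e_2,\dots$ be independent and uniform in $\{0,1\}$.
\begin{enumerate}[label=(\roman*)]
\item For each $\alpha>0$, the function $\varrho_h(\alpha)=\frac1{2h}\P_e(|\sum_ie_ix_i-\alpha|\le h)$ of $(x_i)$ converges in $L^2$ as $h\to0$. Call the limit $\varrho(\alpha)$.
\item Let $k\to\infty$ and $b'\to b$. Let $J_1,J_2$ be disjoint Borel sets, depending on $k$, such that $J_l$ shrinks to $\alpha_l>0$ and $2^k|J_l|\to\mu<\infty$. Then the probability that $x_1+\dots+x_k\le b'$ and some subset sum of $x_1,\dots,x_k$ lies in $J_1\cup J_2$ tends to
$$\Phi(\mu)=\E\big[1-e^{-\mu(\varrho(\alpha_1)+\varrho(\alpha_2))};\ \Sigma\le b\big].$$
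\end{enumerate}
\end{lemma}

By Lemmas \ref{lem:measures} and \ref{lem:poisson}, $\Sigma$ and $\varrho(\alpha)$ are defined $\fm^+$-almost everywhere, and $\Sigma$ is finite and has no atoms. For $\fm^-$, we define $p(t)$ using the limiting $Q$ and $\theta$, and put
\begin{equation}\label{eq:ell}
\ell=\lim_{j\to\infty}2^{-N_j}L_{\eta,s}\Big(\bg\prod_{t_i\le j}p(t_i)\Big).
\end{equation}
Integrals against $\fm^-$ include an average over an independent $\bg$, formed with $Y=\infty$. If $\theta\le1$, we define
\begin{equation}\label{eq:Psisub}
\Psi_b=\Theta_b\int\ell\,d\fm^-,\qquad\Theta_b=\sum_{l=1,2}\frac{\delta F(\alpha_l)F(b-\alpha_l)}{\alpha_l}.
\end{equation}
If $\theta>1$, we define
\begin{equation}\label{eq:Psisuper}
\Psi_b=\frac1{\fz(\xi)}\sum_{t\in\xi+\Z}\Big(\frac2\theta\Big)^t\iint_{\Sigma\le b}\Big(1-e^{-2^{-t}\ell\,(\varrho(\alpha_1)+\varrho(\alpha_2))}\Big)\,d\fm^-\,d\fm^+.
\end{equation}
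Once these are known to be finite, their continuity in $b$ is clear.

\subsection*{Truncations}
Fix $\alpha_0>0$ such that $I_1,I_2\subset[2\alpha_0K,K]$ for large $Y$. Put
$$J(m)=\bigcup_{d\mid m}\big((I_1\cup I_2)-\log d\big),\qquad\text{so that}\quad|J(m)|=2L_{\eta,s}(m).$$
Let $\P_g$ denote probability given $\bg=g$, and suppose that $g\le Y^{\alpha_0}$. If $\cH$ occurs, the relevant divisor is a divisor of $g$ times a product of points $p_i$. These points satisfy $\log p_i\in J(\bn_Y/p_i)$, and their logarithms sum to at least $\alpha_0K$. Let $\cA,\cA'$ be events such that deleting any one point takes $\cA$ into $\cA'$. Then Mecke's formula, \eqref{eq:primes} and \eqref{eq:tilt} give
\begin{equation}\label{eq:basic}
\P_g(\cH\cap\cA)\ll\frac{\E[\,|J(g\mm_V)|;\cA']}K\ll\tau(g)\frac{\cM}{\cB}\,\E^*[2^{-N_V}L_\eta(\mm_V);\cA'].
\end{equation}
Deleting a point lowers $\max_jW_j$ by at most $1$. So Lemmas \ref{lem:L}(ii) and \ref{lem:ends}(i) yield
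\begin{equation}\label{eq:trunc}
\P_g(\cH)\ll\tau(g)\cM,\qquad\P_g(\cH\setminus\cE_R)\ll\tau(g)(3/4)^R\cM.
\end{equation}
Recall that $\tau(g)\ll g^{1/6}$ and $\E\bg^{1/3}\ll1$. It follows that
\begin{equation}\label{eq:upper}
\P(\cH)\ll\cM,
\end{equation}
uniformly for $\eta\asymp1$ and fixed $\alpha_0$, and that the values $g>g_0$ contribute $O(g_0^{-1/6}\cM+Y^{-\alpha_0/3})$. The law of $\bg$ converges along the sequence, so it suffices to treat each fixed $g$.

Fix $g$ and $R$, and let implied constants depend on them. In the rest of this section, $o(1)$ refers to taking the limit first along the sequence and then as $T\to\infty$. Put
$$\mm=g\mm_{V-T},\qquad\cA_T=\{\log\mm\le2^{-T/2}K\}.$$
The mass of $\nu$ is $O(1)$, and Mecke's formula gives $\int\log\mm\,d\nu\ll2^{-T}K$. Deleting a point changes $\log\mm$ by $O(2^{-T}K)$. Hence Markov's inequality and \eqref{eq:basic} give
\begin{equation}\label{eq:AT}
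\nu(\cA_T^c)=o(1),\qquad\P_g(\cH\cap\cE_R\setminus\cA_T)=o(\cM).
\end{equation}
On $\cA_T$, for large $T$ and $Y$, the set $J(\mm)$ lies in $(0,K]$ and within $2^{1-T/2}K$ of $\{\alpha_1K,\alpha_2K\}$. Lemmas \ref{lem:L}(i) and \ref{lem:ends}(i) give
\begin{equation}\label{eq:stable}
\int(\ell_T-\ell_{V-T})\,d\nu\ll T^{-1/2}.
\end{equation}
For fixed $T$, the bounded function $\ell_T$ of the points in $(0,T]$ converges almost everywhere to its counterpart in \eqref{eq:ell}.

Let $\Psi^{g,R}$ be obtained from $\Psi_b$ by fixing $\bg=g$, replacing $\fm^-$ by $\fm_R^-$, and replacing $\fm^+$ by $\fm^+_{R+d}$ in the term $t=d+\xi$. We will find an event between $\cH\cap\cE_R\cap\cA_T$ and $\cH$ whose $\P_g$-probability is $(\Psi^{g,R}+o(1))\cM$. The proposition then follows from \eqref{eq:trunc}, \eqref{eq:AT} and monotone convergence as $R\to\infty$.

\subsection*{The case $\theta\le1$}
Condition on $\mm$, and assume $\cA_T$. Let $Z$ count the subsets of the points in the last $T$ blocks whose logarithms have sum in $J(\mm)$. The empty set is not counted. Of two distinct subsets, one contains a point missing from the other, so two applications of \eqref{eq:anti} give
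$$\E Z(Z-1)\ll_T(|J(\mm)|/K)^2.$$
Let $X$ be the sum of the logarithms of all the points in these blocks, and let $X'$ be an independent copy. A uniformly random subset splits a Poisson process of doubled intensity into two independent copies of the original. Thus, by \eqref{eq:tilt},
$$\E[Z;\ \log\bn_Y\le bK]=e^{\theta_YT/2}\,\P\big(X\in J(\mm),\ X+X'\le bK-\log\mm\big).$$

Let $J$ be the part of $J(\mm)$ near $\alpha_lK$. By Mecke's formula, $\E[X;X\in J]$ is the mean of $\sum(\log p)/p$ over the primes of the last $T$ blocks with $\log p\in J-X$. (The smallest prime of these blocks may carry only part of its weight.) By \eqref{eq:primes} this sum is always $O(|J|)$. It is asymptotic to $\delta|J|$ if $X\le(\alpha_l-2^{2-T/2})K$, and it vanishes if $X>(\alpha_l+2^{1-T/2})K$. Therefore
$$\P(X\in J)=\big(\delta F(\alpha_l)/\alpha_l+o(1)\big)|J|/K.$$
If $\alpha_1\ne\alpha_2$, the two parts of $J(\mm)$ have equal measure. In either case, the inequalities $Z-Z(Z-1)\le1_{Z\ge1}\le Z$ give
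$$\P_g(\cH\mid\mm)=e^{\theta_YT/2}\frac{L_{\eta,s}(\mm)}K\big(\Theta_b+o(1)+O_T(2^{W_{V-T}})\big).$$
Let $\cE_R'$ be the event that $W_j<R$ for $j\le V-T$. By \eqref{eq:tilt},
\begin{equation}\label{eq:submain}
\frac{\P_g(\cH\cap\cE_R'\cap\cA_T)}{\cM}=\frac1\cB\,\E^*\Big[\ell_{V-T}\big(\Theta_b+o(1)+O_T(2^{W_{V-T}})\big);\ \cE_R'\cap\cA_T\Big].
\end{equation}

Leaving the last $T$ blocks empty shows that $\P^*(\cE_R',W_{V-T}=-d)\le e^{1.4T}\cB\,\nu(D=d+T)$. By Lemma \ref{lem:ends}(ii), for fixed $T$ the measure $\P^*(\cdot\cap\cE_R')/\cB$ therefore has bounded mass, and under it $W_{V-T}\to-\infty$. In particular, the mass of $\cE_R'\setminus\cE_R$ tends to $0$. So in \eqref{eq:submain} we may drop the term $O_T(\cdot)$ and replace $\cE_R'$ by $\cE_R$. By \eqref{eq:AT}, \eqref{eq:stable} and Lemma \ref{lem:ends}(ii), the right side is
$$\Theta_b\int\ell_T\,d\nu+o(1)=\Psi^{g,R}+o(1).$$

\subsection*{The case $\theta>1$}
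By \eqref{eq:basic}, $\P_g(\cH\cap\cE_R,D>d)\ll\cM\,\nu(D>d)$. By Lemma \ref{lem:ends}(iii) the last factor is uniformly small for large $d$. So we may fix $D=d>-R$. By \eqref{eq:tilt},
$$\P_g(\cH\cap\cE_R,\ D=d)=2^{d+v-V}\cM\,\nu(\cH,\ D=d).$$

Condition on the first $V-T$ blocks, assuming $\cA_T$, and on fixed sizes for the last $T$ blocks, with total $k$. By \eqref{eq:primes}, $\log p(V-t)\sim2^{-t}K$ uniformly for $0\le t\le T$. Moreover, for $t$ uniform in a block, $\log p(V-t)$ and $2^{-t}K$ give asymptotically equal probabilities to each interval of fixed length $\epsilon$ away from the ends of their range. We may therefore couple the last $k$ primes with variables $x_i$ as in Lemma \ref{lem:poisson} so that, with probability tending to $1$, $|\log p_i-Kx_i|\le\epsilon$ for all $i$. The thick set $J(\mm)$ has $O(K)$ endpoints, and each nonempty subset sum of the $x_i$ has density $O(2^T)$. So replacing $\log p_i$ by $Kx_i$ changes the conditional probability of $\cH$ by $O_{k,T}(\epsilon)$ in the limit, and $\epsilon$ is arbitrary.

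After this replacement, $\cH$ is the event in Lemma \ref{lem:poisson}(ii), with $b'=b-(\log\mm)/K$ and $J_1\cup J_2=J(\mm)/K$. If $\alpha_1=\alpha_2$, we split this set arbitrarily into two parts of equal measure. In either case
$$2^k|J_l|=2^{-d-(v-V)}\ell_{V-T}.$$
By \eqref{eq:stable}, this is within $T^{-1/4}$ of $2^{-d-\xi}\ell_T$ outside a set of $\nu$-measure $o(1)$.

For an infinite sequence of block sizes, let $\mathrm{err}_T\le1$ be the supremum of the absolute difference between the probability in Lemma \ref{lem:poisson}(ii) and $\Phi(\mu)$. The supremum is taken with $k=N_T$, over $\mu\le2^{-d}(\eta+1)\tau(g)$, and over all data for which $J_l$, $2^k|J_l|$ and $b'$ are within $T^{-1/4}$ of $\alpha_l$, $\mu$ and $b$. That lemma shows that $\mathrm{err}_T\to0$ almost everywhere, so $\int\mathrm{err}_T\,d\fm^+_{R+d}\to0$.

Let a bar denote the $\fm^+_{R+d}$-average given the first $T$ block sizes. Outside the exceptional sets, the conditional probability of the modified event is $\overline\Phi(2^{-d-\xi}\ell_T)+O(\overline{\mathrm{err}}_T)$. Integrating with Lemma \ref{lem:ends}(iii), and then letting $T\to\infty$, we obtain
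$$\nu(\cH,\ D=d)\longrightarrow\frac{\theta^{-d-\xi}}{\fz(\xi)}\iint\Phi(2^{-d-\xi}\ell)\,d\fm_R^-\,d\fm_{R+d}^+.$$
Summing over $d$ gives $\P_g(\cH\cap\cE_R)/\cM\to\Psi^{g,R}$. This proves Proposition \ref{prop:model}. \qed

\section{Proof of Proposition \ref{prop:transfer}: From the Model to the Integers}

Let $\chi(n)$ indicate that $n$ has a divisor in $(y,z]$. If $d$ is such a divisor and $q\mid n/d$, then $\chi(n/q)=1$. Hence
\begin{equation}\label{eq:sandwich}
\chi(n)\log(n/z)\le\sum_{q\mid n}\Lambda(q)\chi(n/q)\le\chi(n)\log n.
\end{equation}
Put $\psi_Q(t)=\sum_{q\le t,\,q\in\S_Q}\Lambda(q)$. The sum of the middle expression over $n\in\S_Q\cap[1,x]$ is
\begin{equation}\label{eq:middle}
\sum_{m\in\S_Q}\chi(m)\psi_Q(x/m)=x\,\Pi(x)\,\E\bigg[\chi(\bn_x)\frac{\psi_Q(x/\bn_x)}{x/\bn_x}\bigg].
\end{equation}
The function $\psi_Q(t)/t$ is bounded, vanishes for $t<1$, and tends to $\delta$ uniformly on $\QQ$. The same computation with $\chi$ replaced by $1$ gives Wirsing's formula, uniformly on $\QQ$:
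\begin{equation}\label{eq:wirsing}
S_Q(x)\sim\delta F(1)\frac{x\,\Pi(x)}{\log x}=\frac{e^{-\gamma\delta}}{\Gamma(\delta)}\frac{x\,\Pi(x)}{\log x}.
\end{equation}
Now take $z=2y$. All main terms are $\gg x/(\log x)^3$. We may therefore ignore the integers $n\le xe^{-\sqrt{\log x}}$, and those whose squarefull part exceeds $e^{\sqrt{\log x}}$. The others satisfy $\sum_{p\mid n}\log p\sim\log n\sim\log x$.

\medskip\noindent\textit{Proof of (i).}
As $\log z=o(\log x)$, \eqref{eq:sandwich} shows that \eqref{eq:middle} equals $(1+o(1))H_Q(x,y,2y)\log x$, up to a negligible error. We have $\chi(\bn_x)=\chi(\bn_{2y})$, and $\bn_x/\bn_{2y}$ is independent of $\bn_{2y}$. Given $\bn_{2y}$, the mean of the fraction in \eqref{eq:middle} is bounded, and it tends to $\delta F(1)$ uniformly for $\bn_{2y}\le(2y)^b$, for each fixed $b<\infty$. By Proposition \ref{prop:model} with $Y=2y$, the expectation in \eqref{eq:middle} is
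$$\big(\delta F(1)\Psi_b+O(\Psi_\infty-\Psi_b)+o(1)\big)\cM(2y).$$
Let $b\to\infty$ and use \eqref{eq:wirsing}.

\medskip\noindent\textit{Proof of (ii).}
Fix $w\ge0$ and a small $\epsilon>0$, and consider the slice $xe^{-w-\epsilon}<n\le xe^{-w}$. We count each factorization $n=pm$ with weight $\log p/\log x$. If $d\mid n$, then $d$ or $n/d$ divides $m$. So $\chi(n)=1$ exactly when $m$ has a divisor in $(y,2y]\cup[n/2y,n/y)$. On the logarithmic scale, this set lies between two sets $I_1^\pm\cup I_2^\pm$ that do not depend on $n$, with $\eta=\log2\pm2\epsilon$ and $s=|w+\log(2y^2/x)|$.

For given $m\le x$, the sum of $\log p$ over $p\in Q$ with $pm$ in the slice is $O(xe^{-w}/m)$. If $m\le x^b$ with $b<1$ fixed, it is asymptotic to $\delta xe^{-w}(1-e^{-\epsilon})/m$. Apply Proposition \ref{prop:model} with $Y=x$, and let $b\to1$. The contribution of the slice then lies between the two quantities
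$$\frac{\delta x\,\Pi(x)}{\log x}\,\cM(x)\,e^{-w}(1-e^{-\epsilon})\Big(\Psi_1\big(Q,\xi;\log2\pm2\epsilon,|w+\log(2\beta)|;\alpha,1-\alpha\big)+o(1)\Big).$$
Since $\eta$ and $s$ may vary along the sequence in Proposition \ref{prop:model}, a diagonal argument shows that $\Psi_1$ is continuous in them. Thus the Riemann sums over any bounded range of $w$ converge as $\epsilon\to0$. By the same argument and \eqref{eq:upper}, a slice with $\epsilon=1$ and $w\le\sqrt{\log x}$ contributes $O(e^{-w}S_Q(x)\cM(x))$. Together with \eqref{eq:wirsing}, this proves (ii).

\medskip\noindent\textit{Proof of (iii).}
Take $x=N^2$. An integer $n\in\S_Q$ is counted by $A_Q(N)$ exactly when it has a divisor in $[n/N,N]$. This interval is preserved by $d\mapsto n/d$, and has logarithmic length $w$ when $n=xe^{-w}$. The proof of (ii) applies with $\eta=w$ and $s=0$. The bound for a slice acquires a factor $1+w$, and the range $w\le\epsilon$ contributes $O(\epsilon S_Q(x)\cM(x))$ in the limit. \qed

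\section{The Phase Transition in the Leading Constant}\label{sec:constant}

\begin{lemma}\label{lem:M}
Let $Q$ converge in $\QQ$, let $Y,Y'\to\infty$, and let $\log Y/\log Y'\to\alpha\in(0,1]$. If $\theta\le1$, then $\cM(Y')\sim\alpha^{1-\delta}\cM(Y)$. If $\theta>1$, then
\begin{equation}\label{eq:Msuper}
\cM(Y)\sim\fz(v)\frac{e^{-\lambda/2}\lambda^v}{v\,\Gamma(v+1)\log Y},\qquad\frac{\cM(Y')}{\fz(v(Y'))}\sim\alpha^{G(\delta)}\frac{\cM(Y)}{\fz(v(Y))}.
\end{equation}
\end{lemma}

\begin{proof}
We have $v(Y')-v(Y)\to h:=-\log\alpha/\log2$ and $\lambda(Y')-\lambda(Y)\to\theta h$. Suppose $\theta\le1$. By Lemma \ref{lem:ends}(ii) and \eqref{eq:ballot}, the sums defining $\cB$ at $Y$ and at $Y'$ are both concentrated on $k\sim\lambda$ with $v-k\to\infty$. Their terms are asymptotically equal there, which gives the first claim. If $\theta>1$, the first formula in \eqref{eq:Msuper} is Lemma \ref{lem:ends}(iii). By Stirling's formula, its last factor changes by $e^{h-\theta h/2}(\theta/2)^h=\alpha^{G(\delta)}$ in the limit.
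\end{proof}

Put
$$\cL(\zeta)=\int_0^\infty e^{-w}\int\ell^\zeta\,d\fm^-\,dw,$$
where $\ell$ is formed with $\eta=\log2$ and $s=|w+\log(2\beta)|$. For $\theta\le1$, Proposition \ref{prop:transfer}, \eqref{eq:Psisub} and Lemma \ref{lem:M} give
\begin{equation}\label{eq:Csub}
\cC=\frac{e^{-\gamma\delta}}{\Gamma(\delta)}(1-\alpha)^{\delta-1}\cL(1).
\end{equation}
Here we used $\Theta_1=\delta c_\delta^{-2}(\alpha(1-\alpha))^{\delta-1}$ if $\alpha>0$, and $\Theta_\infty=2\delta/c_\delta$ and $L_{\eta,0}=\frac12L_{\eta,\infty}$ if $\alpha=0$.

For $\theta>1$, define $\sigma=\sigma(\delta)\in(0,1)$ by $2^\sigma=2/\theta$, and put $\zeta_m=\sigma+2\pi im/\log2$. Poisson summation gives, for $u>0$,
$$\sum_{t\in\xi+\Z}2^{\sigma t}\big(1-e^{-2^{-t}u}\big)=-\frac1{\log2}\sum_{m\in\Z}\Gamma(-\zeta_m)u^{\zeta_m}e^{-2\pi im\xi}.$$
Define
$$\cR(\zeta)=\begin{cases}\displaystyle\int\varrho(1)^\zeta\,d\fm^+,&\alpha=0,\\[8pt]
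\displaystyle c_\delta\,\alpha^{\zeta+\delta-1/\log2}\int_{\Sigma\le1}\big(\varrho(\alpha)+\varrho(1-\alpha)\big)^\zeta\,d\fm^+,&\alpha>0.\end{cases}$$
The sum over $t$ is $\asymp_\delta u^\sigma$, and $0<\cC<\infty$. Hence $\cL(\sigma)$ and $\cR(\sigma)$ are both positive and finite. We may therefore integrate term by term in \eqref{eq:Psisuper}, and Lemma \ref{lem:M} yields
\begin{equation}\label{eq:Csuper}
\fz(v)\,\cC=-\frac1{\log2}\sum_{m\in\Z}\Gamma(-\zeta_m)\cL(\zeta_m)\cR(\zeta_m)e^{-2\pi imv},
\end{equation}
where $v$ is the third argument of $\cC$. The same two formulas give $\cC'$, if we take $\alpha=\frac12$ and form $\ell$ with $\eta=w$ and $s=0$.

\begin{proof}[Proof of Theorem \ref{thm:fixed} and of \eqref{eq:tableconst}]
Under \eqref{eq:old}, $\lambda(y)-\theta v(y)$ converges. Also $\cB\to1-\theta$ if $\theta<1$, and $\cB\sim(2\pi v)^{-1/2}$ if $\theta=1$. The three asymptotic formulas now follow from \eqref{eq:wirsing}, \eqref{eq:Msuper} and Stirling's formula. The function $f_{Q,\alpha}$ is a positive multiple of the series in \eqref{eq:Csuper}, whose coefficients decay exponentially.

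Let $\theta<1$. By Lemma \ref{lem:measures} and \eqref{eq:tilt},
$$(1-\theta)\int\ell\,d\fm^-=\lim_{t\to\infty}e^{-\lambda(t)/2}\,\E L_{\eta,s}(\bn_t).$$
The prime factors of $\bg$ above $t$ do not affect this limit, since $\E\tau(\bg)<\infty$. As $e^{\lambda(t)/2}/\Pi(t)$ tends to a positive limit, \eqref{eq:Csub} and \eqref{eq:wirsing} give \eqref{eq:subconst}. They also give \eqref{eq:tableconst}, by dominated convergence and the identity
$$\int_0^\infty e^{-w}L_w(a)\,dw=\int_0^\infty e^{-w}\Big(w+\sum_{i<\tau(a)}\min\Big\{w,\log\frac{d_{i+1}}{d_i}\Big\}\Big)dw=\tau(a)-\sum_{i<\tau(a)}\frac{d_i}{d_{i+1}}.$$

It remains to prove non-constancy. The integral in $\cR(\zeta)$ involves neither $Q$ nor $\delta$. Every density is attained by a set satisfying \eqref{eq:old}, so this integral is finite and positive for real $\zeta\in[\sigma(1),1)$. It is therefore holomorphic in the strip $\sigma(1)<\Re\zeta<1$ and has countably many zeros there. Exclude $\delta=1$, and every $\delta$ for which $\sigma(\delta)$ is the real part of a zero. It now suffices to show that $\cL(\zeta_m)\ne0$ for some $m\ne0$.

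Here $\beta=0$, so $\eta=\log2$ and $s=\infty$. The numbers $\cL(\zeta_m)$ are the Fourier coefficients of the image of $\ell^\sigma d\fm^-$ under $\log\ell/\log2\bmod1$. We show that this measure does not have a bounded density, so it is not a multiple of Lebesgue measure.

Restrict to $\bg=1$, which has positive probability. Consider a Poisson process of rate $0$ on $(0,T_0]$ and rate $1/3$ on $(T_0,T]$. Adding its $i$-th prime $p$ changes the normalized measure only if $\log p$ is within $\eta$ of one of at most $3^{i-1}$ numbers $\log(d/d')$. By \eqref{eq:anti}, the probability that $\ell_T\ne\eta$ is
$$\ll\sum_{T_0<j\le T}2^{-j}\,\E3^{N_j}\le\sum_{j>T_0}2^{-j}e^{2(j-T_0)/3}\ll2^{-T_0},$$
because $e^{2/3}<2$. Fix a large $T_0$. For large $T$, with probability at least $\frac12$ we have $\ell_T=\eta$ and $|N_T-T/3|\le T^{2/3}$. On this event the Poisson law of rate $1$ has relative density $\gg e^{-2T/3}3^{N_T}\gg e^{-0.31T}$, and $2^{W_T}\ll e^{-0.46T}$.

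By Lemma \ref{lem:measures}, $\fm^-$ dominates the product of the rate $1$ law on $(0,T]$ with a translate of $\fm_1^-$ on $(T,\infty)$. By the same lemma and Lemma \ref{lem:L}(i), the integral of $\ell_T-\ell$ against this translate is $O(2^{W_T})$. Markov's inequality now gives a constant $C$ such that
$$\fm^-\big(\eta-Ce^{-0.46T}\le\ell\le\eta\big)\gg e^{-0.31T}$$
for all large $T$. This rules out a bounded density.
\end{proof}

\section{Proof of Theorem \ref{thm:general}: Sets Without a Density}\label{sec:general}

We may assume that $z\le y^{1.1}$. Indeed, for larger $z$ the claimed order is $x\Pi(x)/\log x$. The lower bound then follows from the case $z=y^{1.1}$. The upper bound follows from $S_Q(x)\ll x\Pi(x)/\log x$, which is a consequence of \eqref{eq:middle} with $\chi$ replaced by $1$.

Put $\eta=\log(z/y)$. We first show that
\begin{equation}\label{eq:HL}
H_Q(x,y,z)\asymp_c\frac{x\,\Pi(x)}{\log x\,\log y}\,\E L_\eta(\bn_y).
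\end{equation}
By \eqref{eq:Lbounds} and Mertens' theorem, replacing $y$ by a fixed power of itself changes $\E L_\eta(\bn_y)$ and $\Pi(y)$ by bounded factors.

By \eqref{eq:sandwich} and \eqref{eq:middle}, $H_Q(x,y,z)\ll x^{3/4}+x\Pi(x)\E\chi(\bn_z)/\log x$. Form $J(m)$ with $I_1=I_2=(\log y,\log z]$. Then
$$\chi(n)\log y\le\sum_{q\mid n}\Lambda(q)1_{\log q\in J(n/q)}.$$
Since $\P(\bn_z=qm)\le\P(\bn_z=m)/q$, \eqref{eq:primes} gives $\E\chi(\bn_z)\ll\E L_\eta(\bn_z)/\log y$. This proves the upper bound in \eqref{eq:HL} for every $Q$.

For the lower bound we follow the local-to-global argument of \cite{Ford,FordRough}. In \eqref{eq:middle}, keep only the integers $m=apa'\in\S_Q$ such that $a\le y^{1/5}$, $\log p\in J(a)$, $a'\le x^{1/10}$, and all prime factors of $a'$ exceed $z$. Since $y^{4/5}<p\le z$, this representation is unique. Also $\chi(m)=1$ and $m\le x^{3/4}$. The hypothesis on $Q$ gives $\psi_Q(x/m)\gg_cx/m$ and $\sum_p1/p\gg_cL_\eta(a)/\log y$.

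By \eqref{eq:Lbounds} and $\log n=\sum_{q\mid n}\Lambda(q)$, we have
$$\E\log\bn_t\ll\log t,\qquad\E[L_\eta(\bn_t)\log\bn_t]\ll(\log t)\,\E L_\eta(\bn_t).$$
Apply Markov's inequality, with $t$ a small fixed power of $x$ in the first case and of $y$ in the second. This gives $\sum_{a'}1/a'\gg\Pi(x)/\Pi(y)$ and $\sum_aL_\eta(a)/a\gg\Pi(y)\E L_\eta(\bn_y)$. With \eqref{eq:sandwich}, we obtain \eqref{eq:HL}.

We note in passing that \eqref{eq:HL}, \eqref{eq:wirsing}, and Lemmas \ref{lem:L}(iii) and \ref{lem:ends}(i), applied to the blocks of Section \ref{sec:model}, give
\begin{equation}\label{eq:positive}
H_Q(x,y,2y)\gg_\QQ S_Q(x)\cM(y)\qquad(Q\in\QQ,\ y\text{ large},\ x\ge y^2).
\end{equation}

For general $Q$, let block $j\ge1$ consist of the primes $p\in Q$ with $p\le y$ and $2^{j+j_0-1}\eta<\log p\le2^{j+j_0}\eta$, each with intensity $1/p$. Since $\log4<1.4$, this is a block system if $j_0$ is a large absolute constant. It has $e^{\lambda/2}\asymp\Pi(y)/\Pi(z/y)$. The cofactor $\bn_y/\mm_V$ is independent of $\mm_V$, and its logarithm has mean $O(\eta)$. So \eqref{eq:Lbounds} and Lemma \ref{lem:L}(iii) give
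$$\E L_\eta(\bn_y)\asymp\eta\,e^{-\lambda/2}\cdot e^\lambda\P^*(\cE_1).$$

It remains to compare $e^\lambda\P^*(\cE_1)$ with the double sum $\mathfrak S$ in the theorem. The former is a sum over multisets of primes, with weight $(2/p)^k/k!$ for a prime of multiplicity $k$. The underlying set $\{p_i\}$ of each multiset occurs in $\mathfrak S$. It receives total weight at most $\prod_i(e^{2/p_i}-1)\ll\prod_i(2/p_i)$, because $p_i>2^{2^i}$. Thus $e^\lambda\P^*(\cE_1)\ll\mathfrak S$.

Conversely, take a set occurring in $\mathfrak S$ and remove its primes with $2\eta<\log p\le2^{j_0}\eta$. What remains satisfies $\cE_{j_0}$, and the possible removed parts have total weight $O(1)$. Hence $\mathfrak S\ll e^\lambda\P^*(\cE_{j_0})\ll e^\lambda\P^*(\cE_1)$ by Lemma \ref{lem:harnack}. \qed

\section{Proof of the Barrier Lemmas}\label{sec:barrier}

For an integer $u\ge1$, let $P_k(u,n)$ be the probability that $k$ independent uniform points of $(0,n]$ satisfy $W_j<u$ for $0\le j\le n$. Put $w=u+n-k$. If $w\le0$ the probability is $0$. If $w\ge1$ it is the generalized Smirnov statistic $Q_k(u,n)$ of \cite{FordSmirnov}. Pyke's formula \cite[Lemma 2.1]{FordSmirnov}, combined with Abel's identity, states that for $n\ge1$,
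\begin{equation}\label{eq:pyke}
P_k(u,n)=\frac w{n^k}\sum_{0\le j<u}\binom kj(j-u)^j(n+u-j)^{k-j-1}.
\end{equation}
Theorem 1 of \cite{FordSmirnov} states that $P_k(u,n)=1-e^{-2uw/k}+O((u+w)/k)$. These give
\begin{equation}\label{eq:ballot}
P_k(u,n)\ll\frac{uw}{n+1},\qquad P_k(1,n)\ge\frac{(1+n-k)^+}{n+1},
\end{equation}
the first bound being trivial for $k\le n/2$. If $u$ is fixed, $n\to\infty$ and $k/n\to r$, then \eqref{eq:pyke} gives
\begin{equation}\label{eq:U}
P_k(u,n)=(U_r(u)+o(1))\,w/n.
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:harnack}]
Let $f_j(h)=\P^*(W_i-W_j<h\text{ for }j\le i\le V)$. Let $\bar f_j$ be the same function when all the means equal $1.4$. With $\pi_\theta$ the Poisson distribution of mean $\theta$,
$$f_V(h)=1_{h\ge1},\qquad f_{j-1}(h)=1_{h\ge1}\,(f_j*\pi_{\theta_j})(h+1).$$
Write $f\preceq\tilde f$ if $f(h')\tilde f(h)\le f(h)\tilde f(h')$ whenever $h<h'$. By the Cauchy--Binet formula, convolution with a log-concave sequence without internal zeros preserves both $\preceq$ and log-concavity; see \cite{Karlin}. Thus each $\bar f_j$ is log-concave. Also $\pi_{\theta_j}\preceq\pi_{1.4}$. So $f_j\preceq\bar f_j$ implies
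$$f_j*\pi_{\theta_j}\preceq\bar f_j*\pi_{\theta_j}\preceq\bar f_j*\pi_{1.4}.$$
All these sequences are positive for $h\ge1$. By downward induction, $f_j\preceq\bar f_j$ for all $j$.

Put $n=V-j$, and let $n-D$ be Poisson with mean $1.4n$. Then $\P(D=-i)\le1.4^i\,\P(D=0)$ for $i\ge0$, and so
\begin{equation}\label{eq:shift}
\E(h+D)^+\ll h\,1.4^h\,\E(1+D)^+.
\end{equation}
The same holds for any smaller mean. By \eqref{eq:ballot},
$$f_j(h)/f_j(1)\le\bar f_j(h)/\bar f_j(1)\ll h^2\,1.4^h\ll(3/2)^h.$$
The case $j=0$ is the first claim.

For $j<V$, the probability that $W_i<W_j$ for all $i>j$ is
$$e^{-\theta_{j+1}}f_{j+1}(1)\gg(2/3)^hf_{j+1}(h+1)\ge(2/3)^hf_j(h).$$
So $\P^*(\cE_R,W_j=R-h)$ is at most $O((3/2)^h)$ times the probability that $\cE_R$ holds and $j$ is the last visit to $R-h$. This is also true for $j=V$. These last events are disjoint, and the second claim follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:measures}]
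Take $n-k\to\infty$ in \eqref{eq:U}. With \eqref{eq:ballot}, this shows that $U_r$ is non-decreasing and that $e^r=U_r(1)\le U_r(u)\ll u$. Conditioning on the first block in \eqref{eq:U} gives
$$U_r(u)=\sum_{0\le i\le u}\pi_r(i)U_r(u+1-i).$$
So the first density is a martingale in $T$. The second is one as well, because the walk has mean zero and never falls by more than $1$ in a step. Kolmogorov's extension theorem gives the measures, and they increase because their densities do.

If $r<1$, averaging \eqref{eq:U} over $k$ shows that $\sup_jW_j<u$ has probability $(1-r)U_r(u)$ at rate $r$. Hence $(1-r)\fm_R^-$ is the Poisson law restricted to $\sup_jW_j<R$, and this supremum is almost surely finite.

At rate $1$, each value of $N_j$ has probability $O(j^{-1/2})$. So \eqref{eq:ballot} gives $\fm_R^-(W_j=R-h)\ll Rh^2j^{-3/2}$ when $r=1$. After reversing time, it also gives $\fm_w^+(W_j=h-w)\ll wh^2j^{-3/2}$. Finally $\int N_j\,d\fm_w^+\ll_wj^2$. The integrability claims follow.
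\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:ends}]
For fixed $\epsilon>0$, the weights $\P^*(N_V=k)$ grow geometrically for $k\le(1-\epsilon)\min(\lambda,V)$. Comparing with the last of these terms, we find $c'=c'(\epsilon)>0$ with
\begin{equation}\label{eq:lowertail}
\P^*\big(N_V\le(1-2\epsilon)\min(\lambda,V)\big)\ll_\epsilon e^{-c'V}\cB.
\end{equation}

(i) By \eqref{eq:ballot}, $\P^*(\cE_1)\asymp\E^*(1+D)^+/V$. This is $\asymp\cB$, since $D^+\le(v-N_V)^+\le(1+D)^+$ and $\P^*(D=0)\le1.4\,\P^*(D=1)$.

Put $j_*=1+\min(j,V-j)$, and condition on $N_V=k\gg V$. The binomial probability that $W_j=R-h$ is $O(j_*^{-1/2})$. Given this value, \eqref{eq:ballot} applied on each side of $j$ shows that $\cE_R$ has probability
$$\ll\frac{Rh}{j+1}\cdot\frac{h(R+D)^+}{V-j+1}.$$
By \eqref{eq:shift} and \eqref{eq:lowertail}, it follows that $\nu(W_j=R-h)\ll_Rh^2j_*^{-3/2}$. Multiply by $2^{R-h}$ and sum over $h$ and $j$.

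(ii) For fixed $d$ we have $\P^*(D=d+1)/\P^*(D=d)\to1/\theta\ge1$. Hence $\P^*(D=d)=o(V\cB)$, and $D\to\infty$ in $\nu$-measure by \eqref{eq:ballot}. Values of $N_V/V$ bounded away from $\theta$ from below are excluded by \eqref{eq:lowertail}. Those above $\theta$ are excluded by the barrier if $\theta=1$, and by the law of large numbers if $\theta<1$, when $\cB\to1-\theta$. The same concentration holds for the sum defining $\cB$.

Given $N_V=k$ with $k/V\to r$, any fixed number of block sizes are asymptotically independent Poisson variables of mean $r$. Prescribe the first $T$ sizes; only finitely many choices respect the barrier. By \eqref{eq:U}, the conditional probability of these sizes and $\cE_R$ is asymptotic to their $\fm_R^-$-mass times $(R+D)/V\sim1-k/v$. Summing over $k$ proves (ii).

(iii) The ratio $\P^*(D=d)/\P^*(D=0)$ tends to $\theta^{-d}$, and it is at most $\theta_Y^{-d}$ for $d\ge0$. This gives the formula for $\cB$.

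Fix $D=d$ and the first and last $T$ block sizes, and let $W_j'=W_V-W_{V-j}$. In the last $T$ blocks the barrier reads $W'_j>-(R+d)$. In the middle blocks, by \eqref{eq:U}, it holds with probability asymptotic to
$$U_1(R-W_T)(R+d+W_T')/V.$$
This proves pointwise convergence to the stated limit. Also, \eqref{eq:U} gives
$$\nu(D=d)\to\fz(\xi)^{-1}\theta^{-d-\xi}U_1(R)(R+d)^+,$$
and \eqref{eq:ballot} supplies a summable majorant. So the total masses converge to the mass of the limit, and Scheff\'e's lemma gives convergence in total variation.
\end{proof}

\section{Proof of the Poisson Law for Subset Sums}\label{sec:poisson}

We use the method of moments. Sorting tuples of subsets by the flag of subspaces that they generate is an idea found in \cite{FGK}.

\begin{proof}[Proof of Lemma \ref{lem:poisson}]
Let $j(i)$ be the block of $t_i$. Then $x_i\le2^{1-j(i)}$, and $x_i$ has density $O(2^{j(i)})$. The hypothesis gives
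\begin{equation}\label{eq:summable}
\sum_i2^{-j(i)}<\infty,\qquad\sum_i2^{j(i)-i}<\infty.
\end{equation}
Fix $n\ge1$, and let implied constants depend on $n$. Let $A$ be an $n\times\infty$ matrix with independent uniform entries in $\{0,1\}$, and let $A_k$ consist of its first $k$ columns. We write $Ax$ and $A_kx$ for the corresponding vectors of subset sums. Let $i_1<\dots<i_n$ be the columns at which the rank increases.

A subspace of dimension $m$ contains at most $2^m$ points of $\{0,1\}^n$. Hence the probability that $A_k$ has rank $m$, with prescribed $i_1,\dots,i_m$, is
\begin{equation}\label{eq:rank}
\ll2^{-i_1-\dots-i_m-(n-m)k}.
\end{equation}
For such a matrix, some $m$ rows have a nonzero integer minor in the columns $i_1,\dots,i_m$. The corresponding coordinates of $A_kx$ therefore have joint density $O(\prod_{l\le m}2^{j(i_l)})$. In particular $Ax$, and $A_kx$ for $k\ge i_n$, have densities $O(\Delta)$, where $\Delta=\prod_{l\le n}2^{j(i_l)}$. By \eqref{eq:summable} and \eqref{eq:rank}, $\E\Delta<\infty$.

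Let $\phi$ be a bounded function of finitely many $x_i$. Let $f_A$ and $f_{A,k}$ be the densities of the signed measures $\E_x[\phi;Ax\in\cdot\,]$ and $\E_x[\phi;A_kx\in\cdot\,]$. Almost surely, each unit vector occurs twice among the columns on which $\phi$ does not depend. The sum of these $2n$ terms has a continuous, compactly supported density, and it is independent of $\phi$ and of the other terms. Since $\sum_{i>k}x_i\to0$ uniformly, $f_A$ is continuous and $f_{A,k}\to f_A$ uniformly.

(i) For $a_1,\dots,a_n>0$, the quantity $\E[\phi\prod_l\varrho_{h_l}(a_l)]$ is the mean over $A$ of the average of $f_A$ on a box centred at $(a_1,\dots,a_n)$. By dominated convergence it tends to $\E f_A(a_1,\dots,a_n)$ as all $h_l\to0$. Taking $\phi=1$, we see that $\varrho_h(\alpha)$ is Cauchy in $L^2$ and bounded in every $L^n$. This proves (i), and shows that
\begin{equation}\label{eq:moments}
\E\big[\phi\,\varrho(a_1)\cdots\varrho(a_n)\big]=\E f_A(a_1,\dots,a_n).
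\end{equation}

(ii) Put $J=J_1\cup J_2$ and $\Xi=\mu(\varrho(\alpha_1)+\varrho(\alpha_2))$. Let $Z$ count the subsets of $\{1,\dots,k\}$ with sum in $J$, and write $(Z)_n=Z(Z-1)\cdots(Z-n+1)$. Then
$$\E[\phi\,(Z)_n]=2^{nk}\,\E\big[\phi;\ A_kx\in J^n,\ A_k\text{ has distinct rows}\big].$$
By dominated convergence and \eqref{eq:moments}, the contribution of the matrices of rank $n$ tends to $\E[\phi\,\Xi^n]$.

Now suppose that a contributing $A_k$ has rank $m<n$. Its rows are distinct, and they are nonzero because $0\notin J$ for large $k$. We claim that its column space contains at most $2^m-1$ points of $\{0,1\}^n$. Otherwise, projection onto $m$ independent coordinates maps these points onto $\{0,1\}^m$. Every other coordinate is then a linear form taking only the values $0$ and $1$ on $\{0,1\}^m$. Such a form is zero or a single coordinate, so $A_k$ has a zero or repeated row. This proves the claim.

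For these matrices, \eqref{eq:rank} therefore improves by a factor $(1-2^{-m})^{k-i_m}$. Their contribution is
$$\ll_\phi(2^k|J|)^m\sum_{i_1<\dots<i_m\le k}(1-2^{-m})^{k-i_m}\prod_{l\le m}2^{j(i_l)-i_l},$$
which tends to $0$ by \eqref{eq:summable} and dominated convergence.

We have shown that $\E[\phi\,(Z)_n]\to\E[\phi\,\Xi^n]$ for every $n$. In particular each $(Z)_n$ is bounded in $L^2$, so the convergence extends to all bounded measurable $\phi$. Take $\phi$ to be the indicator of $\{\Sigma\le b,\ \Xi\le B\}$. The Bonferroni inequalities give $\E[\phi;Z=0]\to\E[\phi\,e^{-\Xi}]$, and we let $B\to\infty$. Finally, $\Sigma$ has a density, so the events $\Sigma\le b$ and $x_1+\dots+x_k\le b'$ differ with probability tending to $0$.
\end{proof}

\section*{Index of symbols}
\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{lll}
\hline
\textbf{Symbol}&\textbf{Meaning}&\textbf{Definition}\\
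\hline
$\QQ$&admissible sets of primes&\eqref{eq:hyp}\\
$\Pi,\lambda,v,\cM$&ingredients of the main term&\eqref{eq:M}\\
$\bn_Y,\cH$&random integer and divisor event&\eqref{eq:H}\\
$L_{\eta,s}$&measure of the thickened set of divisors&\eqref{eq:L}\\
$W_j,\cE_R,\P^*$&walk, barrier event, doubled intensity&Section \ref{sec:useful}\\
$\theta,D,\cB,\nu$&rate, final depth, normalization, barrier measure&Section \ref{sec:model}\\
$\fm^-,\fm^+$&limit measures for small and large primes&Lemma \ref{lem:measures}\\
$\ell$&statistic of the small primes&\eqref{eq:ell}\\
$\varrho,\Sigma$&statistics of the large primes&Lemma \ref{lem:poisson}\\
\hline
\end{tabular}
\end{center}

\end{document}
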